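# An Exact Quantization Condition and the Onset of Transport in the Kicked Harper Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The semiclassical "quantized orbit" condition of Satija and Sundaram is replaced by an exact one wherever a single orbit is present. For $K,L\le 0.8\hbar$ and irrational $\hbar/2\pi$, we prove that $K=L$ is the exact phase boundary of the kicked Harper model. The quasienergy spectrum has measure $2|K-L|/\hbar$, and the mean ballistic speed is $(2/\pi)\max(K-L,0)$. For small $\hbar$, the boundary persists in a window of quasienergies up to the first orbit threshold $K/2\hbar=\pi/2$. On the line $K=L$, dynamical localization is shown to fail at every coupling.

PACS numbers: 03.65.Sq, 05.45.Mt, 72.15.Rn

Whether a kicked quantum system localizes, diffuses or accelerates is a central question of quantum chaos. Most answers rest on semiclassical arguments and numerical work. The kicked Harper model,
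$$\mathcal H=L\cos p+K\cos q\sum_n\delta(t-n),\tag{1}$$
is the standard example in which all three kinds of motion are seen. In this letter we determine its phase diagram exactly in an explicit range of couplings, and prove that it never localizes dynamically on the line $K=L$.

Satija and Sundaram [1] took a continuum limit of the tight-binding form of (1). They obtained $H_{scl}=\sin(\bar K\cos q+\bar L\cos p)$, with $\bar K=K/2\hbar$ and $\bar L=L/2\hbar$. Its zero set consists of "quantized" Harper orbits, and a new orbit appears whenever $\bar K=\bar L$ crosses a multiple of $\pi/2$. They inferred that $K=L$ is a phase boundary, proposed $\bar K=\pi/2$ as the onset of diffusion, and associated the thresholds with peaks in transport. By contrast, we keep the operator ordering and take no continuum limit.

Numerical studies find ballistic motion for $K>L$, localization for $K<L$ [2], and mixed phases at strong coupling [3]. The leading term of a high-frequency expansion gives the same boundary [4], but does not show whether later terms broaden it. There are rigorous results on the classical map [5], on generic properties of the quantum map [6], and on its relation to the double kicked rotor [7]. Lawton *et al.* [7] conjectured a Cantor spectrum and noted the lack of transfer matrices. To our knowledge, the transition has been proved only without kicking [8]. Transfer matrices for infinite-range hopping were recently constructed when the potential is a pure cosine [9] or is small [10]. Neither case covers $K\approx L$, where hopping and potential have equal size and infinitely many harmonics.

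We study $U=e^{-2i\bar L\cos p}e^{-2i\bar K\cos q}$ on $\ell^2(\mathbb Z)$. Here $p=m\hbar+\theta$, $e^{iq}|m\rangle=|m+1\rangle$, and $K,L>0$. The average over the quasimomentum $\theta$ is written $\mathbb E$. The number $\alpha=\hbar/2\pi$ is irrational, with continued fraction denominators $s_n$. Let $\Sigma$ be the set of quasienergies $\omega$ with $e^{-i\omega}$ in the spectrum; it does not depend on $\theta$. Transport is measured by
$$P_\nu(t)=\mathbb E\sum_m|m\hbar|^\nu|\langle m|U^t|0\rangle|^2,\qquad v=\lim_{t\to\infty}P_1(t)/t .$$
We consider two ranges of parameters.

- **(a)** $\bar K,\bar L\le 2/5$, with $\hbar$ arbitrary and $I=[-8/5,8/5]$. Since $|\omega|\le2(\bar K+\bar L)$ on $\Sigma$, the interval $I$ contains the whole spectrum.
- **(b)** $\bar K,\bar L<\pi/2$, with $I$ a compact interval in $|\omega|<\pi-2\max(\bar K,\bar L)$, and $\hbar<\hbar_0(\bar K,\bar L,I)$.

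Our results are the following.

**(A)** *In either range, the spectrum in $I$ has these properties.*

- *For $K>L$ it is purely absolutely continuous for almost every $\theta$.*
- *For $K=L$ it has zero measure and no isolated points. It is purely singular continuous whenever $2\theta\notin\hbar\mathbb Z+2\pi\mathbb Z$.*
- *For $K<L$ it is purely singular for almost every $\theta$. If $\ln s_{n+1}/s_n\to0$, it is pure point with exponentially decaying eigenvectors for almost every $\theta$.*

**(B)** *In range (a),*
$$|\Sigma|=\frac{2|K-L|}{\hbar},\qquad v=\frac2\pi\max(K-L,0).\tag{2}$$

**(C)** *For every $K=L$, $P_\nu(t)$ is unbounded for all $\nu>2$. If $\ln s_{n+1}/\ln s_n\to1$, as for the golden mean and almost every $\alpha$, it is unbounded for all $\nu>1$. On the other hand, $v/K\to0$ as $K=L\to0$ and $\hbar\to0$, whatever their ratio.*

Statement (A) proves the phase boundary proposed in [1]. It also proves the conjecture of [7] on the critical line in range (a). The speed in (B) is the mean drift speed of the classical unkicked Hamiltonian $K\cos q+L\cos p$, with no correction from $\hbar$ or from the kicks. By (C), unbounded spreading does not wait for $\bar K=\pi/2$.

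Write $k=\bar K$ and $l=\bar L$, and keep these fixed when $\hbar$ is varied. Expand operators as $Z=\sum Z_{jm}e^{ijp}e^{imq}$, and call $Z$ analytic if its coefficients decay exponentially. Put $\tau(Z)=Z_{00}=\mathbb E\langle0|Z|0\rangle$ and $\|Z\|_2^2=\sum|Z_{jm}|^2$.

Invertibility survives small imaginary shifts of $q$ and $p$, so the inverse of an analytic operator is analytic. Products depend on $\hbar$ only through phases $e^{-ijm\hbar}$. A Neumann series therefore shows that invertibility survives small changes of $\hbar$ at fixed coefficients. The inverse is then Lipschitz in $\hbar$ in an exponentially weighted norm.

The duality $Z_{jm}\to Z_{mj}$ reverses products and preserves $\tau$ and spectra. It acts on $U$ by exchanging $K$ and $L$. A hat will denote this exchange.

The tight-binding operator [1,11] is
$$H=\tfrac1{2i}e^{il\cos p-i\omega/2}(1-e^{i\omega}U)e^{ik\cos q}=\cos(l\cos p-\tfrac\omega2)\,T\cos(k\cos q),\tag{3}$$
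where
$$T=X+V,\qquad X=\tan(k\cos q),\qquad V=\tan(l\cos p-\tfrac\omega2).$$
It reduces to $H_{scl}$ when $q$ and $p$ commute and $\omega=0$. Duality maps it to $\hat H$.

Both ranges satisfy the following *one-orbit condition*, and so do their duals. There is $Y>0$ with $k\cosh Y<\pi/2$ such that, for $\omega\in I$, a smooth path $Z_t$ of invertible analytic operators joins $e^{iq}$ to $H(q-iY,p)$. Define
$$c=\operatorname{Re}\int_0^1\tau(Z_t^{-1}\dot Z_t)\,dt-Y,\qquad\gamma=\hat c-c .\tag{4}$$
Equation (10) below shows that $c$ does not depend on these choices. We now verify the condition and show that *$\gamma$ has the sign of $L-K$*.

In range (a), take $e^Y=3/k$, so that $k\cosh Y<1.53$. The curve
$$\zeta=k\cos(q-iY)-\tfrac\omega2=\tfrac32e^{iq}+\tfrac{k^2}6e^{-iq}-\tfrac\omega2$$
winds once around $0$ and around no other point of $\pi\mathbb Z$. Its distance from $\pi\mathbb Z$ exceeds $2/3$. Since $|\arctan z|\le\operatorname{artanh}|z|$ for $|z|<1$, we get $|\cot\zeta|\le\coth(2/3)<1.72$. With $b=\tan(l\cos p)$ and $\|b\|<0.423$,
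$$H(q-iY,p)=\cos(l\cos p)\,(1+b\cot\zeta)\sin\zeta,\qquad\|b\cot\zeta\|^2<0.53 .$$
Deforming each factor gives the required path.

The mean of $\ln|\zeta|$ is $\ln(3/2)$, and the mean of $\ln|\operatorname{sinc}\zeta|$ can be evaluated on the real contour. Odd powers of $b\cot\zeta$ have zero trace, by $p\to p+\pi$. Hence
$$\gamma=\ln(l/k)+\Gamma(k)-\Gamma(l)+\Psi(l,k)-\Psi(k,l),\tag{5}$$
where $\Psi(k,l)=-\sum_{n\ge1}\operatorname{Re}\tau[(b\cot\zeta)^{2n}]/2n$, and $\Gamma(k)$ is the mean of $\ln\cos x-\ln\operatorname{sinc}(x-\omega/2)$ over $x=k\cos q$. This integrand is concave in $x$, because $\csc^2z-z^{-2}<1$ for $|z|<\pi/2$. So $\Gamma$ is even and concave, and hence nonincreasing for $k>0$.

Next, $\|b\|_2\le0.423/\sqrt2$, $\|l\partial_lb\|_2\le0.472/\sqrt2$ and $\|k\partial_k\cot\zeta\|\le0.212$. Differentiating the series and using the Schwarz inequality gives
$$|l\partial_l\Psi(k,l)|\le\frac{0.472\cdot0.423\cdot1.72^2}{2\cdot0.47}<0.63,\qquad|k\partial_k\Psi(k,l)|\le\frac{0.423^2\cdot0.212\cdot1.72}{2\cdot0.47}<0.07 .$$
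Thus $l\partial_l\gamma>0.3$, while $\gamma=0$ at $k=l$.

In range (b), choose $k\cosh Y$ between $\max_I|\omega|/2+\max(k,l)$ and $\pi/2$. At $\hbar=0$ the shifted operator is the function $\sin(\zeta+l\cos p)$. It has no zeros, and it winds once in $q$ and not at all in $p$. It therefore equals $e^{iq}$ times an exponential, which gives the path.

The same contour shift shows that $c-\ln(k/2)$ is the mean of $\ln\operatorname{sinc}(k\cos q+l\cos p-\omega/2)$. Hence $\gamma=\ln(l/k)$ at $\hbar=0$. By continuity in $\hbar$, the path stays invertible and $\partial_l\gamma$ stays positive for small $\hbar$, uniformly on compact parameter sets.

We now show that *the one-orbit condition produces an exact $2\times2$ transfer matrix*. A solution space of this kind is used for small potentials in [10]. The cosine factors in (3) have positive real part, so the condition also holds for $T$. It persists for $(\omega,\theta)$ in a complex neighborhood of $I\times\mathbb R$, and for nearby $\hbar$.

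Let $\mathcal W_\pm$ be the spaces $\{u:e^{\pm Ym}u_m\in\ell^2\}$, and let $\mathcal W=\{u:e^{-Y|m|}u_m\in\ell^2\}=\mathcal W_++\mathcal W_-$. The condition gives an inverse $G^+$ of $T$ on $\mathcal W_+$. Since $T$ is symmetric, $G^-=(G^+)^t$ inverts it on $\mathcal W_-$. Thus $T$ maps $\mathcal W$ onto itself.

The entries of $X$ decay at a rate larger than $Y$. So $T$ on $\mathcal W$ is a compact perturbation of the direct sum of $T(q-iY,p)$ restricted to $m<0$ and $T(q+iY,p)$ restricted to $m\ge0$. These are homotopic to the restrictions of $e^{\pm iq}$, each of Fredholm index one. Therefore the kernel $\mathcal N(\theta)$ of $T$ in $\mathcal W$ has dimension two.

Let $\chi_n$ project on $m\ge n$. The operator
$$\Pi=1-G^+(1-\chi_0)T-G^-\chi_0T=(G^--G^+)[X,\chi_0]$$
projects on $\mathcal N$ and is analytic in $(\omega,\theta)$. It is also Lipschitz in $\hbar$, because the decay of $[X,\chi_0]$ and the exponential margin in $G^\pm$ absorb the factors of $m$ produced by varying $\hbar$.

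The Wronskian $W(u,w)=u^t[X,\chi_n]w$ is antisymmetric, and on $\mathcal N$ it does not depend on $n$. It is nondegenerate there, because $\Pi w=w$ reads $w_m=W((G^+-G^-)|m\rangle,w)$.

For real parameters $\mathcal N$ is thus the complexification of an oriented real plane bundle over $I$ times a circle. Such a bundle is trivial. Approximating a continuous frame by an analytic one, applying $\Pi$ and normalizing gives a real-analytic frame with $W=1$. In this frame the shift $(\sigma u)_m=u_{m+1}$, which maps $\mathcal N(\theta)$ to $\mathcal N(\theta+\hbar)$, is a matrix $M(\theta)\in SL(2,\mathbb R)$. We write $M_n$ for the matrix of $\sigma^n$.

A vector of $\mathcal N$ that vanishes for $m\ge0$ lies in $\mathcal W_+$, and so is zero. By compactness there is $n_0$ such that
$$\|u\|^2\asymp\sum_{m=0}^{n_0}|u_m|^2\quad\text{on }\mathcal N.\tag{6}$$
The reflection $m\to-m$ maps $\mathcal N(\theta)$ to $\mathcal N(-\theta)$ and reverses $W$. Its matrix satisfies
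$$R(\theta+\hbar)M(\theta)R(\theta)^{-1}=M(-\theta-\hbar)^{-1},\qquad\det R=-1 .\tag{7}$$
The two sides have degrees $-\deg M$ and $\deg M$, so $M$ is homotopic to a constant.

To obtain the quantization condition, replace $\alpha$ by a nearby fraction $r/s$. Let $D(\phi,\theta)$ be the determinant of $H$ on Bloch waves $u_{m+s}=e^{-is\phi}u_m$. It is even and $2\pi/s$-periodic in $\phi$. On $\operatorname{Im}\phi=-Y$ it is homotopic to $\pm e^{is\phi}$, so it has two zeros per period in $|\operatorname{Im}\phi|<Y$. These occur exactly when $e^{-is\phi}$ is an eigenvalue of $M_s(\theta)$. With $\Delta=\operatorname{tr}M_s$, and with duality giving $D(\phi,\theta)=\hat D(\theta,\phi)$, we find
$$D=f\,[\,2\cos s\phi-\Delta(\omega,\theta)\,]=\hat f\,[\,2\cos s\theta-\hat\Delta(\omega,\phi)\,],\tag{8}$$
where $f$ and $\hat f$ have no zeros in the respective strips.

Equation (8) is the exact counterpart of $H_{scl}=0$. It plays the role of Chambers' relation for the unkicked model, approximate versions of which have been proposed for other lattices [12]. For real $\phi,\theta$ and $s>1$, Eq. (3) also gives
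$$D=\prod_{j=1}^s\sin\tfrac12(\omega_j-\omega),\tag{9}$$
where the Bloch quasienergies $\omega_j$ are chosen to have zero sum.

Let $\lambda(\theta)$ be $s^{-1}$ times the logarithm of the spectral radius of $M_s(\theta)$. Jensen's formula applied to (8) gives, for $|y_1|\le Y$ and small $y_2$,
$$\frac1s\int\frac{d\phi}{2\pi}\,\mathbb E\ln|D(\phi+iy_1,\theta+iy_2)|=c+\mathbb E\max\{|y_1|,\lambda(\theta+iy_2)\}.\tag{10}$$
The constant is found at $y_1=-Y$. It does not depend on $y_2$, since $D$ does not wind in $\theta$ there. Compare the multiplicative Jensen formula of [9].

Let $\mathcal L(y)$ be the Lyapunov exponent of $M(\cdot+iy)$, and put $\mathcal L=\mathcal L(0)$. For analytic $SL(2,\mathbb C)$ cocycles this exponent is jointly continuous in the frequency and the cocycle at irrational frequencies [13]. So $\mathbb E\lambda\to\mathcal L$ as $r/s\to\alpha$. Unique ergodicity gives $\limsup\max\lambda\le\mathcal L$. Equating (10) at $(0,y)$ with its dual at $(y,0)$ yields
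$$\mathcal L(y)=\gamma+\max\{|y|,\hat{\mathcal L}\}\qquad(y\text{ small}).\tag{11}$$

If $\mathcal L>0$ and $\mathcal L(y)$ is affine near $0$, the cocycle is uniformly hyperbolic [14]. Then $T$ has no polynomially bounded null vector at nearby quasienergies, so $\omega\notin\Sigma$. By (11), $\mathcal L$ and $\hat{\mathcal L}$ cannot both be positive on $\Sigma\cap I$. On this set, for small $y$, it follows that
$$\mathcal L(y)=0\ \ (K>L),\qquad\mathcal L(y)=|y|\ \ (K=L),\qquad\mathcal L=\gamma>0\ \ (K<L).\tag{12}$$

Let $N$ be the density of states, defined by $\int e^{-it\omega}dN=\tau(U^t)$. Its support is $\Sigma$. Equations (9) and (10) give the Thouless formula
$$c+\mathcal L=\int\ln|\sin\tfrac12(\omega'-\omega)|\,dN(\omega'),\tag{13}$$
first for nonreal $\omega$ and then, by continuity, on $I$.

Define the flux $F_n(u)=\bar u^t[X,\chi_n]u/2i$, and let $\rho(\omega)$ be the rotation number of $M$, in radians. For rational $\alpha$ and fixed $\theta$, the rotation number is constant in gaps. In a band it equals, modulo $2\pi/s$, the $\phi$ of the Bloch wave with positive flux. Differentiating $Tu=0$ shows that the flux fixes the sign of $d\phi/d\omega$, because $\partial_\omega V<0$. The rotation number is therefore monotone, and
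$$dN=|d\rho|/\pi\quad\text{on }I.\tag{14}$$
Both facts pass to the irrational limit, where $\rho$ is continuous and $N$ converges weakly. In particular $N$ has no atoms in $I$, and $\Sigma$ has no isolated points there.

The critical line is treated in two steps. The first adapts Kotani's argument [15]: *for almost every $\omega\in I$ with $\mathcal L=0$, we have $N'(\omega)>0$, and there is an integrable positive definite matrix function $g$ with*
$$M(\theta)g(\theta)M(\theta)^t=g(\theta+\hbar).\tag{15}$$

At the quasienergy $\omega-i\epsilon$ we have $\operatorname{Im}V\asymp\epsilon$, so $T$ has a symmetric inverse $G$ on $\ell^2$. Some column $u$ of $G-G^+$ is nonzero, since otherwise $G^+=G^-$ and $\Pi=0$. This $u$ lies in $\mathcal N$ and decays at $+\infty$. By the Wronskian it is unique up to a factor. Summation by parts gives $F_n=\sum_{m\ge n}\operatorname{Im}V_m|u_m|^2$.

Normalize $F_0=1$. By (6), $F_n$ is comparable to $\|\sigma^nu\|^2$ at fixed $\epsilon$, so $-\mathbb E\ln F_n=2n\mathcal L(\omega-i\epsilon)$. Using (6) again,
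$$C^{-1}\epsilon\,\mathbb E\|u\|^2\le\mathbb E(1-F_{n_0+1})\le2(n_0+1)\mathcal L(\omega-i\epsilon).$$
The function $c$ is smooth and even in $\epsilon$. So (13) gives $\mathcal L(\omega-i\epsilon)/\epsilon\to\pi N'(\omega)<\infty$ almost everywhere on $\{\mathcal L=0\}$. Thus $\mathbb E\|u\|^2$ stays bounded. Since $F_0=1$ bounds $\|u\|$ from below, we also get $N'>0$.

Let $\xi$ be the coordinates of $u$ in the frame. Then $M\xi\xi^*M^*=F_1\,\xi\xi^*(\theta+\hbar)$ with $F_1\le1$, and $\operatorname{Im}\bar\xi_1\xi_2=1+O(\epsilon\|u\|^2)$. Take a weak limit of the measures $\xi\xi^*d\theta$, and let $g$ be the real part of its absolutely continuous density. Then $\det g\ge1$ and $MgM^t\le g(\theta+\hbar)$. Rotation preserves measure, so the determinants of the two sides agree almost everywhere. This forces (15).

The second step is that *(15) implies $\mathcal L(y)=o(y)$*. Renormalization gives related conclusions [8,16], but the reflection symmetry allows a direct proof.

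Let $\Omega$ be the rotation by $\pi/2$, and put $\delta(g)=\mathbb E\operatorname{tr}(g\Omega M^{-1}M')$, where the prime is $\partial_\theta$. Equation (15) says that $Mg\Omega M^{-1}=g(\theta+\hbar)\Omega$. A change of frame therefore alters the integrand by a difference $h(\theta+\hbar)-h(\theta)$ of integrable functions.

The form $\tilde g(-\theta)=RgR^t(\theta)$ also solves (15). Using (7) and $R^t\Omega R=-\Omega$, we get $\delta(\tilde g)=-\delta(g)$. Replacing $g$ by a multiple of $g+\tilde g$, we may assume that $\delta(g)=0$ and $\det g=1$.

With $B=g^{1/2}$, the matrices $B(\theta+n\hbar)^{-1}M_n(\theta)B(\theta)$ are rotations. Subadditivity gives
$$n\mathcal L(y)\le\mathbb E\ln\big\|1+iyE_n+O_n(y^2\|g\|)\big\|,\qquad E_n=B^{-1}M_n^{-1}M_n'B .$$
The real matrix $E_n$ is a sum of the $E_1(\theta+j\hbar)$, each conjugated by a rotation. Its antisymmetric part is therefore $d_n\Omega$, where $d_n$ is a Birkhoff sum of an integrable function with mean $-\delta(g)/2=0$.

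Only this antisymmetric part changes the norm to first order in $y$. Dominated convergence gives $\limsup_{y\to0}\mathcal L(y)/|y|\le\mathbb E|d_n|/n$, and the right side tends to zero by the ergodic theorem.

At $K=L$ this contradicts (12). So (15) has no integrable positive definite solution on $\Sigma\cap I$, and the first step gives $|\Sigma\cap I|=0$.

Eigenvalues are excluded by Aubry duality, as in [16]. The transform
$$\psi\mapsto e^{im\theta}\sum_n\psi_ne^{in(x+m\hbar)}$$
turns $U$ at phase $\theta$ into an operator conjugate to $\hat U$ at phase $x$. Combining this with (3), eigenvectors of $U$ correspond to null vectors of $\hat T$ of the form
$$u_m(x)=e^{im\theta}a(x+m\hbar),\qquad a\in L^2 .\tag{16}$$
Analytic $a$ corresponds to exponential decay.

For such a vector, $g=\operatorname{Re}\xi\xi^*$ solves (15) and has constant determinant. At $K=L$ this determinant must vanish, so $\bar\xi=z(x)\xi$ with $|z|=1$. Then $z(x+\hbar)=e^{2i\theta}z(x)$, which requires $2\theta\in\hbar\mathbb Z+2\pi\mathbb Z$. This proves (A) on the critical line.

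For $K>L$ we use two results on analytic $SL(2,\mathbb R)$ cocycles over an irrational rotation. A cocycle with $\mathcal L(y)=0$ near $y=0$ is analytically conjugate to cocycles converging to a constant on a fixed strip [17]. A cocycle close enough to a constant on a given strip is analytically conjugate to rotations if $\operatorname{dist}(\rho/\pi-n\alpha,\mathbb Z)\ge C^{-1}(1+|n|)^{-2}$ for some $C$ and all $n$; the required closeness does not depend on $C$ [18].

This condition on $\rho$ is invariant under conjugation. By (14), the set $\mathcal G\subset\Sigma\cap I$ where it holds has full $N$-measure in $I$. On $\mathcal G$, Eq. (15) therefore has an analytic solution. The matrix $B=g^{1/2}$ conjugates $M$ to the rotation by an analytic angle $\varphi(\theta)$, with $\mathbb E\varphi=\rho$.

Fix $\omega\in\mathcal G$. At $\omega-i\epsilon$ the matrices $M_n^{\pm1}$ stay bounded for $n\le1/\epsilon$. Put $w=G|0\rangle$ and $u=w-G^+|0\rangle\in\mathcal N$. Then (6) and $\operatorname{Im}V\asymp\epsilon$ give
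$$C^{-1}\|u\|^2-C\epsilon\le\epsilon\|w\|^2\le C|\operatorname{Im}w_0|\le C'(1+\|u\|).$$
So $\epsilon\|w\|^2$ is bounded. By (3), the spectral measure of $|0\rangle$ has finite upper density at $\omega$, and the same holds for every $|m\rangle$. These measures are thus absolutely continuous on $\mathcal G$. For almost every $\theta$ they vanish on $I\setminus\mathcal G$, since their average is $N$.

For $K<L$, Oseledets' theorem shows that, at each $\omega\in\Sigma\cap I$ and for almost every $\theta$, polynomially bounded null vectors are square summable. By Fubini's theorem the spectrum in $I$ is singular for almost every $\theta$.

If $\ln s_{n+1}/s_n\to0$, we follow the duality method of [19] and apply the preceding conjugacy to $\hat M$. The equation $h(x+\hbar)-h(x)=\hat\varphi(x)-\hat\rho$ then has an analytic solution. This produces a vector (16) with analytic $a$ and $\theta=\hat\rho(\omega)$, and hence a normalized, exponentially decaying eigenvector $\psi^\omega$ of $U$.

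Its reflections and translates are eigenvectors at the phases $\pm\hat\rho(\omega)+n\hbar$. Those occurring at a common phase have different quasienergies, so they are orthogonal. Their average weight on $|0\rangle$ is
$$\sum_{\pm}\sum_n\int_{\hat{\mathcal G}}|\psi_n^\omega|^2\frac{|d\hat\rho|}{2\pi}=N(I),$$
which is the whole weight available. By translation the same holds on every $|m\rangle$. They are therefore complete in $I$ for almost every $\theta$, and (A) is proved.

We turn to the measure of the spectrum in range (a), where duality lets us assume $k>l$. The parity argument below extends that of Avron, van Mouche and Simon [20]. The passage to irrational $\alpha$ follows the idea of [21].

Use the convergents $r/s$ with $s$ odd, of which there are infinitely many. Order the quasienergies as $\omega_1\ge\dots\ge\omega_s$. The real function $f$ in (8) is continuous and nonzero throughout range (a), so $f$ and $\hat f$ have one common sign.

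Differentiate (8) and (9) at $\omega=\omega_j$. This shows that $\omega_j$ is strictly monotone in both $\cos s\phi$ and $\cos s\theta$, with direction $(-1)^{s-j}\operatorname{sgn}f$. Each spacing $\omega_j-\omega_{j+1}$ is thus strictly monotone in the two cosines, in the same sense. It cannot vanish at $(\phi,\theta)=(0,\pi)$ or $(\pi,0)$, where the cosines take opposite extreme values.

Chambers' relation gives the same conclusion for the Harper matrix $h=k\cos q+l\cos p$. At these two points the reflection commutes with $U$. Scaling $(k,l)$ to zero causes no level crossing, so the eigenvectors of $U$ have the same sequence of parities as those of $h$.

At these points $h=\kappa(k\,\mathsf C-l\,\mathsf D)$, with $\kappa=1$ and $\kappa=-1$ respectively. Here $\mathsf C$ averages the two cyclic shifts and $\mathsf D=\operatorname{diag}\cos(2\pi mr/s)$. The odd block of $h$ comes from the even block by deleting the first row and column and subtracting $\kappa k$ from the last diagonal entry.

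By interlacing, the number of even levels minus the number of odd levels above any energy lies in $\{0,1\}+\{0,\kappa\}$. The discrete Fourier transform exchanges $\mathsf C$ and $\mathsf D$, so this number also lies in $\{0,1\}+\{0,-\kappa\}$. It is therefore $0$ or $1$, and *the parities alternate*, starting with even.

In each parity block, $\det U=e^{-2i\operatorname{tr}h}$. Continuity in the coupling then gives $\sum\omega_j=2\operatorname{tr}h$ in each block. The even and odd traces of $\mathsf C$ differ by one, as do those of $\mathsf D$. Hence $\sum_j(-1)^{j-1}\omega_j=2\kappa(k-l)$. By (9), this is the exact sum rule
$$\frac12\int_I[\operatorname{sgn}D(0,\pi)-\operatorname{sgn}D(\pi,0)]\,d\omega=4(k-l).\tag{17}$$

For $\omega\notin\Sigma$, the integrand vanishes for large $s$, because $H$ stays invertible. For $\omega\in\mathcal G$, the matrix $M$ changes by $O(s^{-2})$ on passing to $r/s$. So $\Delta=2\cos s\rho+o(1)$, uniformly in $\theta$.

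Since $N'>0$ almost everywhere on $\Sigma$, the image under $\rho$ of Lebesgue measure on $\Sigma$ is absolutely continuous. Thus $\mathcal G$ has full Lebesgue measure in $\Sigma$, and $s\rho$ becomes equidistributed as $s\to\infty$. The set $\Sigma_s\subset\Sigma$ on which $|\Delta|<2$ for all $\theta$ therefore satisfies $|\Sigma_s|\to|\Sigma|$.

On $\Sigma_s$, Eq. (8) shows that the bracket in (17) equals $2\operatorname{sgn}f$. Letting $s\to\infty$ gives $|\Sigma|=4(k-l)$, the first formula in (2).

To find the speed, note that $U^{-1}pU=p+K\sin q$. So $Q_t=(U^{-t}pU^t-p)/t$ is a time average of $K\sin q$. By the mean ergodic theorem it converges in $\|\cdot\|_2$ to a bounded operator $Q$ commuting with $U$. Then $U^{-t}(p-\theta)U^t/t\to Q$ in the strong resolvent sense. Since $P_2\le K^2t^2$, we get $v=\tau|Q|$ at every coupling.

By subadditivity $v=\inf_t\tau|Q_t|$, so $v$ is upper semicontinuous in $\hbar$. At $r/s$ the eigenvalues of $Q$ are $-\hbar\,\partial_\phi\omega_j$. The speed there is $\hbar/\pi$ times the mean total bandwidth, which is at least $|\Sigma_s|$. For $K>L$ this gives $v\ge\hbar|\Sigma|/\pi$.

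For the upper bound we use a commutator estimate of Putnam type [22]. Let $\Phi=U^{-1}\chi_0U-\chi_0$, which is trace class. Its translates sum to $K\sin q/\hbar$, so $v=\hbar\,\mathbb E\operatorname{Tr}(\Phi\operatorname{sgn}Q)$.

For $K>L$ and almost every $\theta$, the spectrum is absolutely continuous. Its multiplicity is at most $\dim\mathcal N=2$. Let $\Phi(\omega)$ be the diagonal of $\Phi$ in the spectral representation. For bounded $\psi(\omega)$, Parseval's identity gives
$$2\pi\int\langle\psi(\omega),\Phi(\omega)\psi(\omega)\rangle\,d\omega=\sum_{t\in\mathbb Z}\langle U^t\psi,\Phi U^t\psi\rangle .$$
The sum telescopes, so its modulus is at most $\|\psi\|^2$. Hence $\|\Phi(\omega)\|\le1/2\pi$, and $v\le\hbar|\Sigma|/\pi$.

For $K\le L$ and almost every $\theta$, the spectral measure is carried by disjoint arcs $A_i$ of arbitrarily small total length. Their spectral projections satisfy $\|\mathsf P_i\Phi\mathsf P_i\|\le2|A_i|$. Approximate $\Phi$ within $\eta$ in trace norm by an operator of rank $n$. Then
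$$|\operatorname{Tr}(\Phi\operatorname{sgn}Q)|\le\sum_i\|\mathsf P_i\Phi\mathsf P_i\|_1\le2n\sum_i|A_i|+\eta .$$
So $v=0$, and (B) is proved.

We now drop all restrictions on the couplings. At $K=L$, duality makes the coefficients of $U^t$ symmetric. A bound on $P_\nu$ would therefore bound $\sum(|j|^\nu+|m|^\nu)|(U^t)_{jm}|^2$. We show that this forces a finite spectrum, and then that the spectrum is infinite. Duality is used for transport bounds in the unkicked model in [23].

Let $Z$ have coefficients supported in $|j|,|m|\le\ell$, and let $s(\ell)$ be the largest denominator $s_n\le\ell$. Any $s(\ell)$ consecutive values of $p/2\pi$ are separated modulo one by at least $1/2s(\ell)$.

The large sieve [24] states that a trigonometric polynomial $a$ of degree $\ell$ obeys $\sum|a(x_i)|^2\le(2\ell+1+\eta^{-1})\|a\|_2^2$ on $\eta$-separated points. Applied to each diagonal of $Z$, it bounds the squared Hilbert–Schmidt norm of any $\ell$ consecutive rows by $10\ell^2\|Z\|_2^2/s(\ell)$. Since $Z$ is block tridiagonal with blocks of size $\ell$,
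$$\|Z\|\le C\ell\,s(\ell)^{-1/2}\|Z\|_2 .\tag{18}$$

Under either hypothesis of (C), $\sum_i2^{(2-\nu)i}/s(2^i)<\infty$. Summing (18) over dyadic shells then shows that the powers $U^t$ are precompact in operator norm. The functions $z^t$ are thus equicontinuous on the spectrum. For distinct points of the unit circle, $\sup_t|z^t-z'^t|\ge\sqrt3$, so the spectrum is finite.

Suppose, then, that $U$ satisfies a monic polynomial equation of degree $n$. The equation continues analytically to $\theta=\pi/2-iy$, where $|e^{-2il\cos p}|=e^{\Lambda\cos m\hbar}$ with $\Lambda=2l\sinh y$. We show that one path dominates its matrix element from $|0\rangle$ to $|ns\rangle$.

For a denominator $s$, let $\delta$ be the distance of $s\hbar$ from $2\pi\mathbb Z$. Let $\eta$ be the least such distance for $j\hbar$ with $0<|j|\le s^{2/3}$. We can choose $s\to\infty$ so that $\eta/\delta\to\infty$. If the partial quotients are bounded, then $\eta\ge C^{-1}s^{-2/3}$ and $\delta\le2\pi/s$. Otherwise take $s=s_i$ with $s_{i+1}/s_i\to\infty$.

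Set $\Lambda=\delta^{-2}\ln s$, and multiply the matrix element by $(s/k)^{ns}e^{-n(s+\Lambda)}$. A path of $U^n$ with jumps $d_i$ and positions $m_i$ now has modulus
$$\prod_{i=1}^nw_{d_i}\,e^{-\Lambda(1-\cos m_i\hbar)},\qquad w_d=|J_d(2k)|\,(s/k)^de^{-s}.$$
Since $|J_d(2k)|\le k^{|d|}/|d|!$, the $w_d$ with $d\ge0$ are bounded by Poisson weights of mean $s$. Those with $d<0$ sum to $O(e^{-s})$. Hence $\sum w_d\le2$ for large $s$, while $w_s\asymp s^{-1/2}$. The contributions are as follows.

- The straight path $m_i=is$ has modulus at least $C^{-1}s^{-(n+n^3)/2}$.
- Paths with some $|d_i-s|>s^{3/5}$ contribute at most $Ce^{-s^{1/5}/C}$.
- Every other path has some $0<|m_i-is|\le s^{2/3}$. Then $m_i\hbar$ lies at least $\eta/2$ from $2\pi\mathbb Z$, so these paths contribute at most $2^ns^{-(\eta/\delta)^2/C}$.
- Lower powers of $U$ contribute $O(e^{-s})$.

The straight path cannot be cancelled, which is a contradiction. This proves the first part of (C). The dominant path gains almost exactly a multiple of $2\pi$ in momentum at each kick. It is *an accelerator mode at complex phase*, and it exists at every coupling.

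For the last part of (C), let $Z$ be a trigonometric polynomial and let $\mathcal D=\sin q\,\partial_p-\sin p\,\partial_q$. At $K=L$,
$$U^{-1}ZU-Z=K\,\mathcal DZ+O(K^2+K\hbar).$$
The left side has zero time average, so $v/K\le\|\sin q-\mathcal DZ\|_2+O(K+\hbar)$. Almost every orbit of $\mathcal D$ is closed in the plane, so the time average of $\dot p=\sin q$ vanishes. By the mean ergodic theorem, $Z$ can be chosen to make the first term arbitrarily small. Thus, as $\hbar\to0$ at fixed $\bar K$, no finite fraction of the momentum transfer is ballistic, even at the thresholds $\bar K=n\pi/2$.

Several questions remain. We have not determined the spectral type outside ranges (a) and (b), or at exceptional phases such as the value $\theta=0$ used in [1]. The finite-time peaks seen there at moderate $\hbar$ are not explained by our results. We also obtain no spreading exponent on the critical line, whereas diffusion has recently been proved for the unkicked model at almost every frequency [25]. The model (1) has been realized with ultracold atoms in a kicked quasicrystal [26], where the sharp boundary and the speed law (2) could be tested.

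**References**

1. I. I. Satija and B. Sundaram, *Quantized orbits and resonant transport*, Phys. Rev. Lett. **84**, 4581 (2000).
2. R. Lima and D. Shepelyansky, Phys. Rev. Lett. **67**, 1377 (1991); R. Artuso, G. Casati and D. Shepelyansky, *ibid.* **68**, 3826 (1992).
3. R. Ketzmerick, K. Kruse and T. Geisel, Phys. Rev. Lett. **80**, 137 (1998); T. Prosen, I. I. Satija and N. Shah, *ibid.* **87**, 066601 (2001).
4. P. Qin, C. Yin and S. Chen, arXiv:1404.4563.
5. T. Jäger, A. Koropecki and F. A. Tal, arXiv:2003.00551.
6. I. Guarneri and F. Borgonovi, J. Phys. A **26**, 119 (1993).
7. W. Lawton, A. S. Mouritzen, J. Wang and J. Gong, arXiv:0807.4276; W. Lawton, arXiv:1111.3475.
8. S. Jitomirskaya, Ann. Math. **150**, 1159 (1999); Y. Last, Commun. Math. Phys. **164**, 421 (1994); A. Avila and R. Krikorian, Ann. Math. **164**, 911 (2006); A. Avila, arXiv:0810.2965.
9. L. Ge, S. Jitomirskaya, J. You and Q. Zhou, arXiv:2306.16387; L. Ge and S. Jitomirskaya, arXiv:2407.08866.
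10. X. Li, Z. Wang, J. You and Q. Zhou, arXiv:2606.29154.
11. S. Fishman, D. R. Grempel and R. E. Prange, Phys. Rev. Lett. **49**, 509 (1982).
12. W. G. Chambers, Phys. Rev. **140**, A135 (1965); M. Gonçalves, B. Amorim, E. V. Castro and P. Ribeiro, SciPost Phys. **13**, 046 (2022).
13. A. Avila, S. Jitomirskaya and C. Sadel, J. Eur. Math. Soc. **16**, 1915 (2014).
14. A. Avila, Acta Math. **215**, 1 (2015).
15. S. Kotani, in *Stochastic Analysis*, edited by K. Itô (North-Holland, 1984), p. 225; P. Deift and B. Simon, Commun. Math. Phys. **90**, 389 (1983).
16. A. Avila, S. Jitomirskaya and C. A. Marx, arXiv:1602.05111.
17. A. Avila, arXiv:1006.0704 and arXiv:2308.11071.
18. J. You and Q. Zhou, Commun. Math. Phys. **323**, 975 (2013), Theorem 1.4 of arXiv:1202.2911; see also A. Avila, B. Fayad and R. Krikorian, arXiv:1001.2878, and X. Hou and J. You, Invent. Math. **190**, 209 (2012).
19. A. Avila, J. You and Q. Zhou, Duke Math. J. **166**, 2697 (2017); S. Jitomirskaya and I. Kachkovskiy, Math. Res. Lett. **23**, 431 (2016).
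20. J. Avron, P. van Mouche and B. Simon, Commun. Math. Phys. **132**, 103 (1990).
21. S. Jitomirskaya and C. A. Marx, Geom. Funct. Anal. **22**, 1407 (2012).
22. C. R. Putnam, *Commutation Properties of Hilbert Space Operators and Related Topics* (Springer, 1967).
23. J. Bellissard, I. Guarneri and H. Schulz-Baldes, Commun. Math. Phys. **227**, 515 (2002).
24. H. L. Montgomery, Bull. Amer. Math. Soc. **84**, 547 (1978).
25. J. Li and J. You, arXiv:2612.27780.
26. T. Shimasaki *et al.*, arXiv:2203.09442.
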